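\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\e}{\varepsilon}
\newcommand{\bv}{{\bf v}}
\title{Loschmidt's Reversal and Boltzmann's Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

``Then try to do it!''
\begin{flushright}
Reply to Loschmidt, attributed to Boltzmann$^{[1]}$
\end{flushright}

\section{Introduction}

Two themes run through Cohen's lecture on Boltzmann$^{[2]}$. One is the dispute
over the H-theorem. The other is the hope that the instability of molecular
motion, as measured by Lyapunov exponents, can be tied to the kinetic theory of
dilute gases, for instance to the eigenvalues of a collision operator. The
lecture states no theorem. I want to join its two themes by answering a
definite question: what does a dilute gas do when its velocities are reversed
at a time $T$, as Loschmidt proposed, but with a small error $\delta$?

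For hard spheres of diameter $\e$, in the Boltzmann-Grad limit, the answer
depends only on the integer $k$ for which $\e^{k+1}\ll\delta\ll\e^k$. The gas
obeys a closed system of $k+1$ kinetic equations. These systems lead step by
step from Boltzmann's equation to its time reverse. I derive them from Newton's
equations, for short times in general and for all times when mechanically
identical gases mix in thermal equilibrium. In the latter case there is a sharp
threshold for large $T$. The gases unmix if $\delta$ is well below $\e^{wT}$
and stay mixed if it is well above, where $w$ is determined by the largest
eigenvalue of a linear collision operator.

\section{Reversal, kinetic theory and chaos.}

In 1967 Orban and Bellemans$^{[3]}$ carried out Loschmidt's proposal on a
computer, for hard disks. The H-function climbed back towards its initial
value, but less and less so as the errors were increased. The mechanism had
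been described by Krylov$^{[4]}$: each collision multiplies an error by about
the ratio of the mean free path to the diameter.

In 1975 Lanford$^{[5]}$ derived the Boltzmann equation for short times. For
tagged or colored particles in an equilibrium gas the restriction on the time
was removed by van Beijeren, Lanford, Lebowitz and Spohn$^{[6]}$, and in a
quantitative form by Bodineau, Gallagher and Saint-Raymond$^{[7]}$. I borrow
from them the idea of iterating Lanford's expansion under an a priori bound.
The nonlinear equation has since been derived for as long as it has a regular
solution, by Deng, Hani and Ma, and a recent preprint extends this to other
potentials$^{[8]}$.

In these derivations the configurations whose particles have met in the past
are shown to be negligible. After a reversal, just these configurations govern
the evolution. The closest rigorous work is that of Denlinger and of Bodineau,
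Gallagher, Saint-Raymond and Simonella$^{[9]}$, who identify the small sets on
which molecular chaos fails and so explain why Lanford's theorem does not apply
to the reversed gas. As far as I know, no kinetic equation has been derived for
a gas whose reversal is only partly successful.

On the side of chaos, van Zon, van Beijeren and Dellago$^{[10]}$ gave each
particle a ``clock'' which counts the amplifications of its error. In a
collision both clocks are set to one more than the larger of the two. By a
heuristic argument they obtained the largest Lyapunov exponent from the speed
of a front of clock values, and van Zon and van Beijeren later included the
velocity dependence of the collision frequency. The clock rule and the idea of
a front speed are theirs. Finite errors add a new effect, because a particle
that has lost its way misses old collisions and causes new ones. Related formal
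theories exist for many-body echoes and for two copies of a quantum
system$^{[11]}$.

\section{Return of the Gas - Two Theorems}

Consider hard spheres of diameter $\e$ on the unit torus ${\mathbb T}^3$. Each
has a color $c$ from a finite set, without mechanical effect. I write
$z=(x,v,c)$ and include a sum over $c$ in integrals over $z$. Let $f_0(z)$ be
continuous, with $0\le f_0\le C_0e^{-\beta_0|v|^2}$. The initial state is the
Poisson process of intensity $\e^{-2}f_0$, conditioned on the absence of
overlaps. Let $f^\e_n(t)$ be its $n$-particle correlation function at time $t$,
multiplied by $\e^{2n}$. For $n$ non-overlapping spheres, $f_n^\e(0)$ is
$f_0^{\otimes n}$ times the probability that the gas leaves room for them, so
\begin{equation}\label{init}
(1-{\rm const}\cdot n\e)\,f_0^{\otimes n}\le f_n^\e(0)\le f_0^{\otimes n}.
\end{equation}

At time $T$ each velocity is replaced according to
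\[
v_i\;\longrightarrow\;-\big(\sqrt{1-\delta^2}\,v_i+\delta\xi_i\big),
\]
where the $\xi_i$ are independent with density
$M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. The reversal has {\em precision}
$k=0,1,2,\dots$ if $\delta/\e^k\to0$ and $\delta/\e^{k+1}\to\infty$ as
$\e\to0$. It has precision $\infty$ if $\delta=O(\e^j)$ for every $j$.

The gas then runs for another time $T$. Let $F_n^\e(t)$ be its rescaled
correlation functions at the physical time $2T-t$, with the signs of the
velocities changed back. The return thus runs from $t=T$ down to $t=0$, and a
perfect echo means $F_n^\e=f_n^\e$. With $\bv=(v_1,\dots,v_n)$, I shall use the
bound
\begin{equation}\label{B}
f_n^\e(t),\;F_n^\e(t)\le C^ne^{-\beta|\bv|^2}
\qquad\mbox{for all $n$, $0\le t\le T$ and small $\e$.}
\end{equation}

Put $V=v_*-v$, $v'=v+(V\cdot\omega)\omega$, $v_*'=v_*-(V\cdot\omega)\omega$ and
$D=\partial_t+v\cdot\nabla_x$. Stars and primes on functions have the usual
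meaning, and colors do not change in a collision. Further,
\begin{gather*}
\int b\,\{\cdots\}=\sum_{c_*}\iint(V\cdot\omega)_+\{\cdots\}\,d\omega\,dv_*,\\
\nu[f]=\int b\,f_*,\qquad Q^+(f)=\int b\,f'f_*',\qquad Q(f)=Q^+(f)-f\nu[f].
\end{gather*}
Let $f$ solve the Boltzmann equation $Df=Q(f)$ with $f(0)=f_0$. The unknowns of
the return are $P_1,\dots,P_k$, which depend on $(t,x,v)$, and $\ell(t,z)$. Set
$P_0=P_{-1}=0$ and
\[
\Pi_j=P_j(t,x,v')P_j(t,x,v_*'),\qquad P=P_k,\qquad g=fP,\qquad F=g+\ell .
\]
The {\em echo equations} are
\begin{align}
-DP_j&=\int b\,f_*\Pi_{j-1}-P_j\,\nu[f+\ell],\qquad 1\le j\le k,\label{P}\\
-D\ell&=\int b\,\big\{F'F_*'-g'g_*'+ff_*(\Pi_k-\Pi_{k-1})
+f'f_*'P(1-P_*)\big\}-\ell\,\nu[F],\label{l}
\end{align}
with $P_j(T)=1$ for $1\le j\le k$ and $F(T)=f(T)$. They imply
\begin{equation}\label{F}
-DF=Q(F)-Q(g)+\int b\,\big\{ff_*P'P_*'-f'f_*'PP_*\big\}.
\end{equation}
All equations are meant in integrated form along free trajectories. I call a
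solution {\em regular} if it is continuous, $0\le P_1\le\dots\le P_k\le1$, and
$\ell\ge0$ has a Gaussian bound in $v$.

The following reading is helpful, although the proof does not rely on it. $P_j$
is the fraction of the particles that are still on their old track and have a
clock below $j$, and $\ell$ is the density of lost particles. The gain terms in
(\ref{l}) describe, in turn, collisions involving a lost particle, retraced
collisions that use up the precision, and collisions that are missed because
the partner does not come.

\medskip
\noindent{\bf Theorem 1.} {\em Let the reversal have precision $k<\infty$ and
let (\ref{B}) hold. Then the Boltzmann equation has a continuous solution on
$[0,T]$ with a Gaussian bound, the echo equations have a unique regular
solution, and for every $n$ and $t$
\[
f_n^\e(t)\to f(t)^{\otimes n},\qquad F_n^\e(t)\to F(t)^{\otimes n}
\qquad\mbox{in $L^1$ as $\e\to0$.}
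\]
For precision $\infty$ the same limits hold with $F=f$. For $k<\infty$,
\begin{equation}\label{contact}
\|F(t)-f(t)\|_1\le C_1\big(C_1(T-t)\big)^{k+1},
\end{equation}
where $C_1$ depends only on $C$, $\beta$ and $T$. The bound (\ref{B}) does hold

(a) for every $f_0$, if $T\le T_0(C_0,\beta_0)$;

(b) for every $T$, if $\sum_cf_0(x,v,c)=M(v)$.}

\medskip
The cases $n=1,2$ show that the rescaled empirical distribution converges to
$F$ in probability. For $k=0$ one has $P=0$, and (\ref{F}) is the Boltzmann
equation in physical time, so that the H-theorem is not disturbed. By
(\ref{contact}), each further power of $\e$ makes the gas retrace its evolution
to one more order in $T-t$.

To state the long time result, define on $L^2(M\,dv)$, without colors,
\[
\nu=\int b\,M_*,\qquad Ku=\int b\,M_*(u'+u_*'),\qquad Lu=\int b\,M_*u_* .
\]
The linearized Boltzmann operator is $K-L-\nu$. The mean collision frequency is
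$\bar\nu=\int\nu M\,dv=4\sqrt\pi$. Let $\Lambda(\gamma)$ be the largest
eigenvalue of $A_\gamma=e^\gamma K-\nu$, and put
\[
w=\min_{\gamma>0}\frac{\Lambda(\gamma)}{\gamma}.
\]
Let $\gamma_*$ be the smallest minimizer. We shall see that
$4.3\,\bar\nu<w<6.1\,\bar\nu$.

\medskip
\noindent{\bf Theorem 2.} {\em Let $\sum_cf_0=M$, and let
$f_{\rm mix}(x,v,c)=M(v)\iint f_0(y,u,c)\,dy\,du$ be the completely mixed
state.

(a) With an absolute constant $C_2$, for all $k$ and $T$,
\[
\|F(0)-f_0\|_1\le C_2\,e^{-\gamma_*(k-wT)} .
\]

(b) If $T\to\infty$ and $\limsup k/T<w$, then $\|F(0)-f_{\rm mix}\|_1\to0$.}

\section{Mechanics of the return.}

I prove Theorem 1 in seven steps.

\medskip
1. {\em Collision histories.} The correlation functions $G_n$ of a hard sphere
system at two times are related by Lanford's series
\begin{equation}\label{series}
G_n(t)=\sum_{m\ge0}{\cal Q}_{n,m}(t,t')\,G_{n+m}(t').
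\end{equation}
It holds almost everywhere for measurable densities with Gaussian bounds, and
its terms are unaffected by changes on null sets$^{[12]}$. By reversibility it
holds for either sign of $t'-t$.

The $m$-th term is an integral over histories. One starts with the $n$ given
spheres at time $t$ and follows the hard sphere flow towards $t'$. At each of
$m$ ordered times one chooses a parent, with position $x$ and velocity $v$, and
adds a sphere $(x+\e\omega,v_*,c_*)$, provided it overlaps no other. I call this
a {\em node}. If the two spheres approach each other in the direction of time
being followed, they collide at once. This is a {\em scattering} node, of
weight $|V\cdot\omega|$. Otherwise it is a {\em crossing} node, of weight
$-|V\cdot\omega|$. One multiplies the weights by $G_{n+m}(t')$ at the final
state, and sums and integrates over all choices. Lanford's
estimate$^{[5,12]}$ says that
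\begin{equation}\label{est}
|G_{n+m}|\le e^{-\beta|\bv|^2}\quad\Longrightarrow\quad
|{\cal Q}_{n,m}G_{n+m}|\le e^n\big(C_\beta|t-t'|\big)^me^{-\beta|\bv|^2/2}.
\end{equation}
Its proof uses nothing about the motion except conservation of energy.

To compute $F_n^\e(t)$, I follow a {\em rising} history from $t$ to $T$, then
use
\begin{equation}\label{kick}
F_N^\e(T,\bv)=(1-\delta^2)^{-3N/2}\;{\mathbb E}\,
f_N^\e\Big(T,\frac{\bv-\delta\xi}{\sqrt{1-\delta^2}}\Big)
\end{equation}
at fixed positions and colors, and then follow a {\em falling} history from $T$
to $0$. The falling spheres come back to the nodes of the rising history and
may collide there. These recollisions are not negligible and must be computed.

\medskip
2. {\em Limit histories.} In a limit rising history the particles are points
which move freely between their nodes. They draw a forest $\Gamma$ of straight
edges in space-time, with time pointing upwards. Each node has one lower and
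two upper edges. I prolong the $n$ lowest edges down to time $0$, and call the
upper ends of $\Gamma$ its {\em tips}.

In a limit falling history each particle is {\em free} or {\em bound}. A bound
particle moves down an edge of $\Gamma$ and carries a clock
$j\in\{0,\dots,k-1\}$. A particle whose clock is set to $k$ becomes free, and
free particles ignore the nodes of $\Gamma$. At time $T$ there is one particle
at each tip, and its clock is set to $0$. The rules are as follows.

\begin{itemize}
\item[(R1)] If two bound particles with clocks $i,j$ reach a node of $\Gamma$,
they collide, with the vector $\omega$ of that node. At a scattering node this
puts the parent on the lower edge; its clock is set to $1+\max(i,j)$, and the
other particle becomes free. At a crossing node both become free.
\item[(R2)] If only one bound particle reaches a node of $\Gamma$, it goes
straight on. If it is the parent at a crossing node, it stays bound with the
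same clock. Otherwise it becomes free.
\item[(R3)] A particle added during the fall is free. Its parent becomes free
if it is scattered, and is unchanged otherwise.
\end{itemize}

\noindent{\bf Lemma.} {\em Fix the numbers of nodes and the choices of parents.
For almost all starting configurations, node parameters and $\xi$, the hard
sphere history exists for small $\e$. Its weights and its state at time $0$
converge to those of the limit history.}

\medskip
The next two steps prove this.

\medskip
3. {\em There are no accidental encounters.} Through each node, rising or
falling, draw four straight lines in ${\mathbb T}^3\times[0,T]$, with
velocities $v,v_*,v',v_*'$. The first is the line on which the parent arrives.
The other three are {\em born} at the node. The lines of the $n$ starting
particles are born at time $0$. All limit particles move on these lines.

For almost all parameters, two lines meet only at a node to which both belong.
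To see this, note that there are finitely many ways to assign to each node the
previously constructed line on which it lies. Fix one, and add the nodes in the
order of their construction. The starting lines almost surely do not meet. A new
node almost surely lies on no old line but its own, since that line meets the
others at finitely many times. Each of the six differences of $v,v_*,v',v_*'$
has an absolutely continuous distribution under $d\omega\,dv_*$, because it is
isotropic and, at fixed directions, proportional to $|V|$. The velocities with
which a line from the node would meet a given line not through the node form
countably many curves. Two lines through the node meet again only if their
relative velocity is a multiple of a lattice vector. Both events have measure
zero, which proves the assertion.

A falling particle that is not on $\Gamma$ moves on a line below the birth time
of that line. It entered that line at its birth, and no other particle did. The
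four lines of a node of $\Gamma$ are born no later than that node. Hence only
the particles on the two upper edges can arrive at a node of $\Gamma$, and only
the parent arrives at a newly made node.

It follows that, as long as positions and velocities converge, an added sphere
overlaps no other. Apart from the immediate collisions at scattering nodes, the
only possible collisions are between two spheres that fall along the upper edges
of a node of $\Gamma$. In particular, the rising hard sphere history has exactly
the limit velocities, and its positions are within $O(\e)$ of the limit ones.

\medskip
4. {\em The clocks decide which collisions are retraced.} Put
$\delta_j=\delta\e^{-j}$. Then $\delta_j\ll\e$ for $j<k$, and
$\e\ll\delta_k\ll1$. In this step a particle whose clock has been set to $k$
keeps that value as long as it stays on $\Gamma$.

Compare a falling sphere on $\Gamma$ with the rising sphere on the same edge at
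the same time. Let its clock be $j$, last set at time $t_a$. I claim that the
differences in velocity and position are
\begin{equation}\label{dev}
\Delta v=\delta_j\big(u+o(1)\big),\qquad
\Delta x(t)=\delta_j\big((t-t_a)u+o(1)\big).
\end{equation}
Here $u$ is a linear function of the $\xi_i$ of the tips above the edge. Its
range is ${\mathbb R}^3$ if $j=0$. Otherwise its range is the plane
$V_a^\perp$, where $V_a$ is the vector $v_*-v$ of the node at time $t_a$. At
time $T$ the claim holds by (\ref{kick}), with $u=-\xi_i$, and free motion
preserves it.

Suppose two such spheres reach a node of $\Gamma$ with time $t_r$ and vector
$\omega$. Let $j$ be the larger of their clocks. Let $W$ be the velocity of the
added particle relative to the parent just above the node. For both kinds of
node $W\cdot\omega>0$. Under free motion the relative position of the falling
spheres at time $t_r+\e\theta$ would be
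\begin{equation}\label{rel}
\e\,\big[\,\omega+\delta_{j+1}\big(y+o(1)\big)
+\theta\big(W+O(\delta_j)\big)\big],
\end{equation}
where $y$ is the sum of $\pm(t_r-t_a)u$ over those of the two whose clock is $j$.

The linear map $\xi\mapsto y$ is onto modulo $W$. Indeed, the two possible
terms of $y$ depend on disjoint sets of the $\xi_i$, so the range of $y$
contains ${\mathbb R}^3$ or some $V_a^\perp$. The vector $W$ is fixed before the
velocity $v_*$ of the higher node $a$ is chosen. Thus $V_a\cdot W\ne0$ almost
surely, and $V_a^\perp$ and $W$ span ${\mathbb R}^3$.

Let first $j=k$. For almost every $\xi$ the vector $y$ is not parallel to $W$,
and $\delta_{k+1}\to\infty$. The distance of the line (\ref{rel}) from the
origin is then much larger than $\e$. The spheres miss each other, as the rules
require.

Let now $j<k$, so that $\delta_{j+1}\to0$. As $\theta$ decreases, (\ref{rel})
first has length $\e$ at
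$\theta=-\delta_{j+1}\big(y\cdot\omega/W\cdot\omega+o(1)\big)$. The spheres
collide, with contact vector
\[
\omega+\delta_{j+1}\big(\eta+o(1)\big),\qquad
\eta=y-\frac{y\cdot\omega}{W\cdot\omega}\,W .
\]
Their new velocities therefore converge to those of (R1). At a scattering node
the parent stays on $\Gamma$. Its position error at the collision is
$O(\delta_j)=o(\delta_{j+1})$. Expanding its velocity change
$(W\cdot\omega)\omega$ gives (\ref{dev}) with clock $j+1$ and
\[
u=(W\cdot\eta)\,\omega+(W\cdot\omega)\,\eta .
\]
Since $y$ is onto modulo $W$, the vector $\eta$ ranges over all of
$\omega^\perp$. The map $\eta\mapsto u$ is injective there, and $u$ is
orthogonal to $W-2(W\cdot\omega)\omega=V_r$. So the range of $u$ is
$V_r^\perp$. This completes the induction and proves the Lemma. For precision
$\infty$ only the second case occurs, and the clocks can be dropped.

\medskip
5. {\em The limit histories can be summed.} Assume for the moment that $f$ and
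a regular solution of the echo equations exist.

Let $S$ be a family of free and bound particles at time $t$. Define
$\varphi(t;S)$, by induction on the number of particles, through
\begin{equation}\label{phi}
\frac{d}{dt}\varphi(t;S)=\sum_{i\in S}\big\{Q^+(f)(t,z_i)\,
\varphi(t;S\setminus i)-\nu[f](t,z_i)\,\varphi(t;S)\big\},
\end{equation}
with $\varphi(0;S)=\prod f_0(z_i)$ and $\varphi=1$ for the empty family. The
equation is integrated along the trajectory that (R1) and (R2) assign to $S$
between $t$ and $0$, with $\varphi$ continuous at the nodes. Thus $\varphi(t;S)$
depends only on the part of $\Gamma$ below $t$.

If $i$ is free, then $\varphi(t;S)=f(t,z_i)\varphi(t;S\setminus i)$, since by
induction both sides solve the same equation. By (R3), the two terms in
(\ref{phi}) are therefore the contributions of a scattering and of a crossing
node added to particle $i$. So (\ref{phi}) is the hierarchy whose iteration
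generates the limit falling histories. Choose $C',\beta'$ with
$f_0,\,Q^+(f)\le C'e^{-\beta'|v|^2}$. Conservation of energy and induction on
the number $N$ of particles give
\begin{equation}\label{phibound}
0\le\varphi(t;S)\le\big(C'(1+t)\big)^Ne^{-\beta'|\bv|^2}.
\end{equation}

Next let $\Gamma$ be a forest whose tips are at time $t$. At a given tip, let
the symbol $e_j$, $j<k$, stand for a bound particle with clock $j$, and let
$\emptyset$ stand for no particle. Extend $\varphi$ multilinearly to
combinations of these symbols, one combination for each tip. A free particle is
then $e_k=f\,\emptyset$. With $p_j=P_{j+1}-P_j$, define
\begin{equation}\label{Phi}
\Phi(t;\Gamma)=\varphi\Big(t;\bigotimes_{{\rm tips}\ i}a(t,z_i)\Big),\qquad
a=\ell\,\emptyset+\sum_{j<k}p_je_j .
\end{equation}
Since $\sum p_j\le1$, $\Phi$ has a bound of the form (\ref{phibound}). At time
$T$ one has $a=e_0$, so $\Phi(T;\Gamma)$ is $\varphi$ at the start of the fall.
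If $\Gamma$ has no nodes, bound particles behave like free ones, and
$\Phi=(\ell+fP)^{\otimes n}=F^{\otimes n}$.

I claim that $\Phi$ solves the hierarchy of the limit rising histories,
\begin{equation}\label{rise}
-\frac{d}{dt}\Phi(t;\Gamma)=\sum_{{\rm tips}\ i}\int b\,
\big\{\Phi(t;\Gamma_i^{\rm sc})-\Phi(t;\Gamma_i^{\rm cr})\big\}.
\end{equation}
On the left the tips move freely. On the right a scattering or a crossing node
has just been added at tip $i$. (The limit rules are even in $\omega$, so both
kinds of node can be written with the kernel $b$.)

By multilinearity it suffices to look at one tip. By (\ref{phi}),
differentiation replaces $e_j$ by $Q^+(f)\,\emptyset-\nu[f]e_j$. On the left of
(\ref{rise}), $a$ is therefore replaced by
\[
a^{\rm left}=-\big(D\ell+PQ^+(f)\big)\emptyset
+\sum_{j<k}\big(-Dp_j+\nu[f]p_j\big)e_j .
\]
On the right, expand the two factors $a$ above the new node and pass down
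through the node by (R1) and (R2). Each particle that becomes free gives a
factor $f$. What remains on the lower edge is
\begin{align*}
a^{\rm sc}&=(F'F_*'-g'g_*')\,\emptyset
+f_*\sum_{i,j<k}p_i(v')\,p_j(v_*')\,e_{1+\max(i,j)},\\
a^{\rm cr}&=(PP_*f'f_*'+\ell F_*)\,\emptyset+\ell_*\sum_{j<k}p_je_j .
\end{align*}
The three terms of $a^{\rm cr}$ come from both particles being present, the
parent being absent, and the parent alone being present. We need
$a^{\rm left}=\int b\,\{a^{\rm sc}-a^{\rm cr}\}$. Now
$\sum_{i,j<m}p_i(v')p_j(v_*')=\Pi_m$. Adding the coefficients of
$e_0,\dots,e_{j-1}$ thus gives exactly (\ref{P}). The coefficient of
$\emptyset$, which includes the term $e_k=f\,\emptyset$, gives exactly
(\ref{l}). This proves (\ref{rise}).

For precision $\infty$ there is a single symbol $e$, and I take $a=e$. Then
$a^{\rm sc}=f_*e$ and $a^{\rm cr}=f'f_*'\,\emptyset$, and (\ref{rise}) holds
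again.

\medskip
6. {\em Convergence.} Take common constants $C,\beta$ for the bounds on
$f_n^\e$, $F_n^\e$, $\varphi$ and $\Phi$. Divide the rise from $t$ to $T$ and
the fall from $T$ to $0$ into steps of length at most $1/(2CC_\beta)$. The
estimate (\ref{est}) applies to limit histories too. On each step, iteration of
(\ref{rise}) or (\ref{phi}) therefore gives the series (\ref{series}) for
$\Phi$ or $\varphi$.

Expand $F_n^\e(t)$ and $F(t)^{\otimes n}$ one step at a time, keeping at most
$N_r$ nodes in step $r$. The terms kept in earlier steps are finite in number.
They, and the map (\ref{kick}), take Gaussian bounds to Gaussian bounds,
uniformly for small $\e$. By (\ref{B}) and (\ref{est}), the $L^1$ error made in
step $r$ is then at most $C(n,N_1,\dots,N_{r-1})\,2^{-N_r}$. Choosing
$N_1,N_2,\dots$ in this order makes the total error as small as we please,
uniformly in $\e$.

There remain finitely many integrals over histories. By the Lemma, (\ref{init})
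and the continuity of $f_0$, their integrands converge almost everywhere. Let
$R^2$ be the sum of the squares of the starting and the added velocities. By
(\ref{kick}) and conservation of energy, the velocities at time $0$ satisfy
$R^2\le2|\bv|^2+2\delta^2|\xi|^2$. The integrands, including the density of
$\xi$, are thus bounded for small $\e$ by a polynomial in $R$ and $|\xi|$ times
$\exp(-\beta_0R^2/2-|\xi|^2/4)$. Dominated convergence gives
$F_n^\e(t)\to F(t)^{\otimes n}$. The same argument with a fall of free particles
only gives $f_n^\e(t)\to f(t)^{\otimes n}$.

For (\ref{contact}), expand $F(t)$ in one rising step up to $T$. Do the same for
$f(t)$, using the rules for precision $\infty$. In a tree with at most $k$
nodes, a clock can reach $k$ only when no node is left below it. The terms with
$m\le k$ therefore agree. For small $T-t$ the others are bounded by
(\ref{est}), with constants independent of $k$, because
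$\ell\le F\le Ce^{-\beta|v|^2}$. For larger $T-t$, (\ref{contact}) is trivial if
$C_1$ is large.

\medskip
7. {\em Existence, and the bound (\ref{B}).} Decrease $\beta$ so that
$f\le Ce^{-2\beta|v|^2}$. Let regular data with $\ell\le Ce^{-\beta|v|^2}$ be
given at a time $t_1$. Put $s=t_1-t\in[0,\tau]$, $\beta_s=\beta(1-s/2\tau)$ and
$\langle v\rangle=1+|v|$. Then
\begin{equation}\label{loss}
\int_0^s\langle v\rangle e^{-\beta_{s'}|v|^2}ds'
\le c_\beta\,\tau\,e^{-\beta_s|v|^2}.
\end{equation}
Given a continuous $\ell$ with $0\le\ell\le2Ce^{-\beta_s|v|^2}$, solve the
linear equations (\ref{P}) successively. Their sources increase with $j$ and lie
between $0$ and $\nu[f]$, so $0\le P_1\le\dots\le P_k\le1$. Insert $\ell$ and the
$P_j$ into the integral and into $\nu[F]$ in (\ref{l}), and solve for a new
$\ell$. The integral lies between $0$ and
$C_3\langle v\rangle e^{-\beta_s|v|^2}$, with $C_3=C_3(C,\beta)$. By
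(\ref{loss}), the new $\ell$ obeys the same bounds if $\tau$ is small.

Let two inputs differ by $d$ in the norm
$\sup e^{-\kappa s+\beta_s|v|^2}|\cdot|$, where $\kappa\ge1$. By induction on
$j$, their $P_j$ differ by at most
$c_j\kappa^{-1}\langle v\rangle^je^{\kappa s}d$. In (\ref{l}) each $P_j$ occurs
in $g=fP$ or with a factor $ff_*$ or $f'f_*'$, whose spare Gaussian decay absorbs
these powers. The outputs therefore differ by at most
$(C_4+c_k'/\kappa)\,\tau d$, with $C_4=C_4(C,\beta)$. For large $\kappa$ this is
a contraction. We obtain uniqueness, and existence for a time $\tau$ that depends
only on $C$ and $\beta$. The case $k=0$ is the usual local theorem for the
Boltzmann equation.

On any interval on which $f$ has been constructed, step 6 and (\ref{B}) bound it
by the constants of (\ref{B}). So $f$ can be continued in steps of fixed length
up to $T$. In the same way $\ell\le F$ inherits (\ref{B}), and the solution of
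the echo equations can be continued down to $0$.

Finally, in case (a), (\ref{init}), (\ref{series}) and (\ref{est}) give
(\ref{B}) for $f_n^\e$ if $T$ is small. The map (\ref{kick}) at most doubles $C$
and halves $\beta$ when $\delta$ is small. A second use of (\ref{series}) and
(\ref{est}) gives (\ref{B}) for $F_n^\e$. In case (b) the gas without its colors
is in a Gibbs state. Both the flow and the imperfect reversal preserve this
state, so $f_n^\e,F_n^\e\le M^{\otimes n}$ at all times. Theorem 1 is proved.

\section{The Price of an Echo}

I prove Theorem 2 in five steps. Norms without a subscript refer to
$L^2(M\,dv)$.

\medskip
1. {\em The eigenvalue.} The operators $K$ and $L$ are self-adjoint and
compact$^{[13]}$, and $\nu\ge\nu(0)=\bar\nu/\sqrt2$. From
$2uu_*\le u^2+u_*^2$ one gets $L\le\nu$ as quadratic forms. Hard sphere
scattering is isotropic, so $v'$ and $v_*'$ have the same distribution. Let $G$
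be the standard normal density on the line and put $a=v\cdot\omega$. Then
\begin{equation}\label{K}
Ku(v)=2\int\! d\omega\int_a^\infty\!(r-a)G(r)\,u\big(v+(r-a)\omega\big)\,dr
=2\int\frac{G(v'\cdot\omega)}{|v'-v|}\,u(v')\,dv',
\end{equation}
where $\omega=(v'-v)/|v'-v|$ in the last expression.

Since $K1=2\nu$, the trial function $1$ shows that the top of the spectrum of
$A_\gamma$ satisfies
\begin{equation}\label{trial}
\Lambda(\gamma)\ge(2e^\gamma-1)\bar\nu>0\qquad(\gamma\ge0).
\end{equation}
The essential spectrum is negative and the kernel (\ref{K}) is strictly
positive. So $\Lambda(\gamma)$ is an isolated simple eigenvalue with a positive
eigenfunction, and it is analytic in $\gamma$. It is convex, being the supremum
of $e^\gamma\langle u,Ku\rangle-\langle u,\nu u\rangle$ over normalized
$u\ge0$. By (\ref{trial}) the minimum defining $w$ is attained. Since
$\gamma\Lambda'-\Lambda$ is nondecreasing,
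\begin{equation}\label{star}
\Lambda'(\gamma_*)=w,\qquad
\Lambda(\gamma)-\gamma\Lambda'(\gamma)>0\quad\mbox{for }0<\gamma<\gamma_* .
\end{equation}

\medskip
2. {\em Lost particles multiply more slowly than the clocks produce them.} The
inequality needed is
\begin{equation}\label{gap}
\|K\|<\tfrac52\bar\nu<\Lambda(\gamma_*).
\end{equation}
Take $\chi=e^{|v|^2/6}$ in (\ref{K}), use $|v'|^2=|v|^2-a^2+r^2$, and symmetrize
in $\omega$. This gives
\[
\frac{K\chi}{\chi}=\int d\omega\,e^{-a^2/6}\int|r-a|\,G(r)e^{r^2/6}dr
=\frac32\int d\omega\,e^{-y^2/4}m(y),
\]
where $y=a\sqrt{2/3}$ and $m(y)=\int|r-y|G(r)\,dr$. We have $m'(0)=0$ and
$m''=2G\le\sqrt{2/\pi}=m(0)$, so $m(y)\le m(0)(1+y^2/2)$. Moreover $|y|$ is
uniformly distributed on an interval $[0,X]$. Hence $K\chi/\chi$ is at most
$6\sqrt{2\pi}$ times the mean of $\psi(y)=(1+y^2/2)e^{-y^2/4}$ over $[0,X]$.

This mean is at most $7/6$. Indeed $\psi\le1+y^2/4$, which settles $X\le1$ and
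gives $\int_0^1(\psi-7/6)\,dy\le-1/12$. On $[1,2]$ one has
$\psi\le2/\sqrt e<7/6+1/12$, and for $y\ge2$ one has $\psi\le3/e<7/6$. Schur's
test now gives $\|K\|\le7\sqrt{2\pi}<10\sqrt\pi=\frac52\bar\nu$.

Next, $\Lambda'(\gamma)\le e^\gamma\|K\|$. With (\ref{trial}) and
$\Lambda(\gamma_*)=\gamma_*\Lambda'(\gamma_*)$ this yields
$\frac52\gamma_*+e^{-\gamma_*}\ge2$. The function $\frac52\gamma+e^{-\gamma}$ is
increasing, and it is below $2$ at $\gamma=\ln(7/4)$ because $\ln(7/4)<4/7$. So
$e^{\gamma_*}>7/4$, and (\ref{trial}) completes the proof of (\ref{gap}).

We also obtain the bounds quoted earlier:
$w\ge\bar\nu\min_\gamma(2e^\gamma-1)/\gamma>4.3\,\bar\nu$ and
$w\le\Lambda(1)\le(5e/2-1/\sqrt2)\bar\nu<6.1\,\bar\nu$.

\medskip
3. {\em Above the threshold the gases unmix.} The Gibbs state is preserved, so
Theorem 1 gives $\sum_cf=\sum_cF=M$. Summed over colors, the echo equations are
those of a single color with $f=M$. By uniqueness the $P_j$ do not depend on
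$x$. Put $s=T-t$ and $U_j=1-P_j$. Then $\sum_c\ell=MU_k$, and (\ref{P}) becomes
\begin{equation}\label{U}
\partial_sU_j+\nu U_j=\int b\,M_*(1-\Pi_{j-1})+P_j\,LU_k\;\le\;KU_{j-1}+LU_k,
\end{equation}
with $U_0=1$ and $U_j(0)=0$ for $j\ge1$.

Let $\gamma=\gamma_*$ and $Y(s)=e^{sA_\gamma}1$. The semigroup preserves
positivity and $A_\gamma1\ge0$, so $Y\ge1$. Define
\[
Z(s)=e^{-\gamma k}\int_0^se^{(s-s')(K+L-\nu)}LY(s')\,ds'\ge0,\qquad
\bar U_j=e^{-\gamma j}Y+Z .
\]
Then $\partial_s\bar U_j+\nu\bar U_j=K\bar U_{j-1}+L\bar U_k$, with
$\bar U_0\ge1$ and $\bar U_j(0)\ge0$. The operators $K$ and $L$ are bounded and
preserve positivity. Gronwall's inequality for $\sum_j\|(U_j-\bar U_j)_+\|$
therefore gives $U_j\le\bar U_j$. Since $K+L-\nu\le\|K\|$, it follows from
(\ref{gap}) that
\[
\|U_k(s)\|\le\Big(1+\frac{\|L\|}{\Lambda(\gamma_*)-\|K\|}\Big)\,
e^{-\gamma_*(k-ws)} .
\]
Finally $F-f=\ell-fU_k$, and both terms have integral $\int MU_k\,dv\le\|U_k\|$.
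Taking $s=T$ proves part (a).

\medskip
4. {\em Below the threshold the clocks run out.} Consider the branching process
in which a particle of velocity $v$ splits into two, with velocities
$v',v_*'$, at the rate $(V\cdot\omega)_+M_*\,d\omega\,dv_*$. Let $J_s$ be the
highest generation born by time $s$, the ancestor being generation $0$. The
functions ${\rm Prob}_v(J_s<j)$ satisfy (\ref{P}) with $f=M$ and with $\ell$
left out. By induction on $j$,
\begin{equation}\label{dom}
P_j(T-s,v)\le{\rm Prob}_v(J_s<j).
\end{equation}
I claim that for each $w_1<w$ and almost every $v$,
\begin{equation}\label{speed}
\liminf_{s\to\infty}J_s/s\ge w_1\qquad\mbox{almost surely.}
\end{equation}
The proof follows the method of Kingman and Biggins$^{[14]}$.

By (\ref{star}) there is a $\gamma\in(0,\gamma_*)$ with $\Lambda'(\gamma)>w_1$.
Let $B$ be the unit ball of velocities. Let $\mu_s(n)$ be the expected number of
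particles of generation $n$ alive at time $s$ with velocity in $B$, integrated
over the ancestor's velocity with the measure $1_BM\,dv$. Expanding the
semigroup in powers of $K$ gives, for every $\gamma'>0$,
\[
\sum_ne^{\gamma'n}\mu_s(n)=\langle1_B,e^{sA_{\gamma'}}1_B\rangle
=e^{s\Lambda(\gamma')+O(1)} .
\]
Comparison with values $\gamma'$ on either side of $\gamma$ shows that, at
$\gamma'=\gamma$, the terms with $|n/s-\Lambda'(\gamma)|>\eta$ are negligible
for any $\eta>0$. Some $n$ with $|n/s-\Lambda'(\gamma)|\le\eta$ therefore has
\[
\mu_s(n)\ge\exp\big\{s\big(\Lambda(\gamma)-\gamma\Lambda'(\gamma)
-\gamma\eta-o(1)\big)\big\}.
\]
For small $\eta$ this tends to infinity, by (\ref{star}).

The kernel (\ref{K}) is bounded below on $B\times B$, and $\nu$ is bounded on
$B$. Allow one more splitting during an initial unit of time, and fix a large
$s$. With $N=n+1$ and $\tau=s+1$ we then have $N/\tau>w_1$ and the following
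property. For every ancestor in $B$, the number $X$ of descendants of generation
$N$ that lie in $B$ and are born within time $\tau$ has mean at least $2$.

Treat these descendants as new ancestors and repeat. Since $X\le2^N$, we have for
$\theta=4^{-N}$
\[
{\mathbb E}(1-\theta)^X\le1-\theta\,{\mathbb E}X+\theta/2\le1-\theta .
\]
So $1-\theta$, raised to the size of the population in each round, is a
supermartingale. The population thus survives with probability at least
$\theta$, and on survival $J_{i\tau}\ge iN$ for all $i$.

Let $q(v)$ be the probability that $\liminf J_s/s<w_1$. We have shown that
$q\le1-\theta$ on $B$. If this event occurs for a particle, it occurs for both
children, so $\nu q\le\int b\,M_*q'q_*'$. Multiply by $M$, integrate, and
exchange primed and unprimed velocities. The result is
\[
\int dv\,M\,q\int b\,M_*(1-q_*)\le0 .
\]
The inner integral is strictly positive. Hence $q=0$ almost everywhere, which is
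(\ref{speed}).

\medskip
5. {\em The gases then stay mixed.} Since $\sum_cF=M$, the term $Q(F)$ in
(\ref{F}) is the linear Boltzmann operator $\int b\,\{F'M_*'-FM_*\}$, acting on
each color. The other terms of (\ref{F}) have $L^1$ norm at most
$4\int\nu MP\,dv$. The linear Boltzmann equation for hard spheres on the torus
is a contraction in $L^1$. By a theorem of Ca\~nizo, Cao, Evans and
Yolda\c{s}$^{[15]}$, it reduces the distance of a probability density from $M$,
in the $L^1$ norm with weight $1+|v|^2$, by a factor $Ce^{-\lambda t}$, with
$C$ and $\lambda>0$ independent of the density.

Apply Duhamel's formula to (\ref{F}) between a fixed time $t_1$ and $0$, after
changing the signs of $t$ and $v$. Since $0\le F(t_1)\le M$ and each color keeps
its mass,
\[
\|F(0)-f_{\rm mix}\|_1\le C'e^{-\lambda t_1}
+4\int_0^{t_1}dt\int\nu MP(t,v)\,dv .
\]
Let $T\to\infty$ with $\limsup k/T<w$. By (\ref{dom}), (\ref{speed}) and
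dominated convergence the last term tends to zero. Letting $t_1\to\infty$ proves
part (b), and with it Theorem 2.

\medskip
Let me end with the scope of these results. The borderline errors, with $\delta$
comparable to an integer power of $\e$, are not treated. For general $f_0$ and
long times Theorem 1 assumes (\ref{B}), which I have not proved there. Theorem 2
needs no such assumption. Its critical error can be written as
\[
\delta=e^{-\lambda_+T(1+o(1))},\qquad\lambda_+=w\ln(1/\e),
\]
and $\lambda_+$ has the form that the clock theory$^{[10]}$ predicts for the
largest Lyapunov exponent. I have let $\e\to0$ before $T\to\infty$, so I make no
claim about the exponent defined by the opposite order of limits, nor about
Cohen's question on the viscosity. What has been shown is that the number of
digits needed to carry out Loschmidt's proposal grows in proportion to the time,
at a rate which is fixed by Boltzmann's own collision operator.

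\bigskip
\noindent{\bf References}\\
1. The anecdote is reported in T. Gorin, T. Prosen, T. H. Seligman and
M. \v{Z}nidari\v{c}, ``Dynamics of Loschmidt echoes and fidelity decay'',
arXiv:quant-ph/0607050, section 1.\\
2. E. G. D. Cohen, ``Boltzmann and Statistical Mechanics'', lecture at the
Accademia Nazionale dei Lincei, Rome (1994); arXiv preprint (1996).\\
3. J. Orban and A. Bellemans, ``Velocity-inversion and irreversibility in a
dilute gas of hard disks'', Phys. Lett. A \underline{24}, 620-621 (1967).\\
4. N. S. Krylov, {\em Works on the Foundations of Statistical Physics},
Princeton University Press (1979).\\
5. O. E. Lanford, ``Time evolution of large classical systems'', Lecture Notes
in Physics \underline{38}, 1-111 (1975).\\
6. H. van Beijeren, O. E. Lanford, J. L. Lebowitz and H. Spohn, ``Equilibrium
time correlation functions in the low-density limit'', J. Stat. Phys.
\underline{22}, 237-257 (1980); J. L. Lebowitz and H. Spohn, ``Steady state
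self-diffusion at low density'', J. Stat. Phys. \underline{29}, 39-55 (1982).\\
7. T. Bodineau, I. Gallagher and L. Saint-Raymond, ``The Brownian motion as the
limit of a deterministic system of hard-spheres'', Invent. Math.
\underline{203}, 493-553 (2016).\\
8. Y. Deng, Z. Hani and X. Ma, ``Long time derivation of the Boltzmann equation
from hard sphere dynamics'', arXiv:2408.07818; OpenAI, ``The Boltzmann-Grad
limit for stable radial potentials on regular kinetic intervals'', preprint,
github.com/openai/math (2026).\\
9. (a) R. Denlinger, ``The propagation of chaos for a rarefied gas of hard
spheres in the whole space'', Arch. Ration. Mech. Anal. \underline{229}, 885-952
(2018); (b) T. Bodineau, I. Gallagher, L. Saint-Raymond and S. Simonella,
``One-sided convergence in the Boltzmann-Grad limit'', Ann. Fac. Sci. Toulouse
Math. \underline{27}, 985-1022 (2018).\\
10. R. van Zon, H. van Beijeren and Ch. Dellago, ``Largest Lyapunov exponent for
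many particle systems at low densities'', Phys. Rev. Lett. \underline{80}, 2035
(1998); R. van Zon and H. van Beijeren, ``Front propagation techniques to
calculate the largest Lyapunov exponent of dilute hard disk gases'',
arXiv:nlin/0201044.\\
11. G. Veble and T. Prosen, ``Classical Loschmidt echo in chaotic many-body
systems'', arXiv:nlin/0503043; I. L. Aleiner, L. Faoro and L. B. Ioffe,
``Microscopic model of quantum butterfly effect: out-of-time-order correlators
and traveling combustion waves'', Ann. Phys. \underline{375}, 378-406 (2016).\\
12. S. Simonella, ``Evolution of correlation functions in the hard sphere
dynamics'', arXiv:1205.2789; C. Cercignani, R. Illner and M. Pulvirenti,
{\em The Mathematical Theory of Dilute Gases}, Springer (1994), ch. 4. For the
series and its estimate on the torus see ref. 7 and ref. 9(b), section 2.\\
13. H. Grad, ``Asymptotic theory of the Boltzmann equation, II'', in:
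{\em Rarefied Gas Dynamics}, Vol. I, Academic Press (1963), p.26-59.\\
14. J. F. C. Kingman, ``The first birth problem for an age-dependent branching
process'', Ann. Probab. \underline{3}, 790-801 (1975); J. D. Biggins, ``The
first- and last-birth problems for a multitype age-dependent branching
process'', Adv. Appl. Probab. \underline{8}, 446-459 (1976).\\
15. J. A. Ca\~nizo, C. Cao, J. Evans and H. Yolda\c{s}, ``Hypocoercivity of
linear kinetic equations via Harris's Theorem'', arXiv:1902.10588, Theorem 1.1.

\end{document}
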